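\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\In}{\mathcal{I}}
\newcommand{\Out}{\mathcal{O}}
\newcommand{\gr}{\mathfrak{g}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmS}{Theorem S}
\numberwithin{equation}{section}

\begin{document}

\title[Rational Approximants to Algebraic Functions]{Rational and Meromorphic Approximants to Algebraic Functions: a Proof of Gonchar's Conjecture on the Exact Order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a non-rational algebraic function, holomorphic on a continuum $E$ with connected complement, and let $\rho_n$ be its uniform distance on $E$ to rational functions of degree $n$. The Gonchar--Stahl theorem says that $\rho_n^{1/n}\to\rho^2$, where $\rho$ is determined by a branch cut of minimal condenser capacity. Gonchar conjectured that $\rho_n/\rho^{2n}$ stays between two positive constants. We prove this, with no condition on the branch points and no smoothness of $E$. The same order holds for meromorphic approximation in $L^p$, $0<p\le\infty$, hence for the singular values of Hankel operators with algebraic symbols. Moreover, all but a bounded number of the poles of best approximants lie in any given neighborhood of the minimal cut, along which they follow the Green equilibrium distribution. The proofs rest on a maximum principle for linearized errors whose constant does not depend on the degree.
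\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Our subject is the size of
\[
\rho_n(f,E):=\inf\big\{\|f-r\|_E:\ r\text{ rational},\ \deg r\le n\big\},
\]
where $\|\cdot\|_E$ is the supremum norm on a continuum $E$ with connected complement, and $f$ is a non-rational algebraic function holomorphic on $E$.

By the work of Stahl \cite{St85a,St85b,St86} and of Gonchar and Rakhmanov \cite{GR87},
\begin{equation}
\label{eq:GS}
\lim_{n\to\infty}\rho_n(f,E)^{1/n}=\rho^2,\qquad \rho:=\exp\{-1/\cp(E,K)\},
\end{equation}
where $K$ is the branch cut of $f$ that minimizes the capacity of the condenser $(E,K)$. This determines the error up to a factor $e^{o(n)}$. Gonchar had conjectured more, namely that
\begin{equation}
\label{eq:conj}
0<C_1(f,E)\le\frac{\rho_n(f,E)}{\rho^{2n}}\le C_2(f,E)<\infty.
\end{equation}
The conjecture is recorded as open in Rakhmanov's survey \cite[Sec.~2.3]{Rak16}. We prove it here.

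Estimates as precise as \eqref{eq:conj} were available when the geometry is simple. This is the case for Markov functions under the Szeg\H{o} condition (see \cite[Sec.~2.1]{Rak16}) and for the functions treated by Aptekarev \cite{Ap02} with Riemann--Hilbert methods. For Pad\'e approximants, where $E$ degenerates to a point, Aptekarev and Yattselev \cite{AY15} obtained strong asymptotics when the branch points are in generic position. In general, however, any number of arcs of $K$ can meet at a point, and the jumps of $f$ across them can vanish there to unrelated orders. Besides, results on the disk are usually carried to $E$ by the Faber operator, which need not be bounded; see \cite{An17} for the effect of this on polynomials.

What is known about the poles of best approximants follows the same pattern. Baratchart and Yattselev \cite{BY09} considered meromorphic approximation in $L^p$ of the circle, $p\ge2$, of complex Cauchy transforms on the real line with polar singularities. They showed that the poles follow the Green equilibrium distribution and that only boundedly many of them stay away from the support. The second fact comes from counting the variation of an argument along the real line. For functions with complex branch points, Baratchart, Stahl, and Yattselev found the limit distribution of the poles, first in $L^2$ \cite{BSY12} and then for all $n$-th root optimal approximants on a closed Jordan domain \cite{BSY24}. These two papers allow $o(n)$ stray poles. For algebraic functions we reduce this number to $O(1)$, on any continuum and for any $p>0$.

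We do not use orthogonality. Instead we prove a maximum principle for the pair formed by a denominator $Q$ and the linearized error $Qf-P$. Along the arcs of $K$ it comes from Stahl's symmetry property, which is also the basis of \cite{St86,GR87}. Around a point where arcs meet we use weights of Szeg\H{o} type. Very close to that point we use a nonlinear Wronskian. The ordinary Wronskian is a classical tool when $f$ satisfies a Riccati equation, and we replace that equation with a holomorphic motion that contains all the relevant branches of $f$. The idea of following moving targets by holomorphic motions is taken from Yamanoi's work in value distribution theory \cite{Ya13}. The passage from the disk to an arbitrary continuum relies on Carleson's embedding theorem.

Section~\ref{sec:main} contains the statements and Section~\ref{sec:proofs} the proofs. An example is given in Section~\ref{sec:ex}. Potential-theoretic notation and the classical results we quote are collected in the Appendix.

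\section{Rational and Meromorphic Approximation}
\label{sec:main}

Throughout, $E\subset\overline\C$ is a continuum with more than one point whose complement $D$ is nonempty and connected, and $f$ is a branch of a non-rational algebraic function, holomorphic in a neighborhood of $E$. Let $K\subset D$ be the minimal cut of $f$ (Theorem~S in the Appendix). Then $f$ is single-valued and meromorphic in $\overline\C\setminus K$. Let $\gr_D$ be the Green function of $D$ and $\mu$ the Green equilibrium distribution on $K$. Put
\[
G:=\int\gr_D(\cdot,z)\,d\mu(z),\qquad L:=\frac1{\cp(E,K)},\qquad u:=L-G,\qquad \rho:=e^{-L}.
\]
Thus $u=0$ on $K$ and $0<u<L$ in $D\setminus K$.

Fix a conformal map $\varphi$ of the unit disk $\D$ onto $D$. For $0<p\le\infty$, let $H^p_n(D)$ be the class of meromorphic functions $g$ in $D$ such that $B\cdot(g\circ\varphi)$ lies in the Hardy space $H^p$ for some Blaschke product $B$ of degree at most $n$. We write $\|f-g\|_p$ for the $L^p$ (quasi-)norm of the boundary values of $(f-g)\circ\varphi$, with respect to normalized arclength on $\T$, and set
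\[
\sigma_{n,p}(f,E):=\inf\{\|f-g\|_p:\ g\in H^p_n(D)\}.
\]
Clearly $\sigma_{n,p}\le\rho_n$. When $D=\D$ this is the problem studied in \cite{BY09}, and $\sigma_{n,\infty}$ is the $n$-th singular value of the Hankel operator with symbol $f$ \cite{AAK71}.

We ask how small the error is, where the poles of best approximants lie, and how these approximants behave off $E$. The first question is answered by our main result.

\begin{theorem}
\label{thm:order}
For each $p\in(0,\infty]$ there is a constant $C=C(f,E,p)$ such that
\[
C^{-1}\rho^{2n}\le\sigma_{n,p}(f,E)\le\rho_n(f,E)\le C\rho^{2n},\qquad n\ge0.
\]
In particular, Gonchar's conjecture \eqref{eq:conj} is true.
\end{theorem}

Since $G\le L$, the lower bound is contained in the following inequality, which accounts for each pole separately.

\begin{theorem}
\label{thm:lower}
For each $p\in(0,\infty]$ there is a constant $C=C(f,E,p)$ with the following property. If $n\ge0$ and $g\in H_n^p(D)$ has poles $z_j$, repeated according to multiplicity, then
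\[
\|f-g\|_p\ge C^{-1}\exp\Big\{-2\sum_jG(z_j)\Big\}.
\]
\end{theorem}

The next theorem deals with the other two questions. By Theorem~\ref{thm:order} it applies to best uniform rational approximants, and to best rational or meromorphic approximants in $L^p$.

\begin{theorem}
\label{thm:poles}
Let $p\in(0,\infty]$ and let $g_n\in H^p_n(D)$ satisfy $\|f-g_n\|_p\le M\rho^{2n}$ with $M$ independent of $n$. Denote by $z_{j,n}$ the poles of $g_n$.
\begin{itemize}
\item[(a)] There are $n-O(1)$ poles, and $\sum_ju(z_{j,n})=O(1)$. Hence the number of poles outside any fixed neighborhood of $K$ is bounded.
\item[(b)] Let $0<\tau<L$ and let $X$ be a compact subset of $\{z\in D:G(z)<\tau\}$ free of poles of $f$. Then, with $C$ independent of $n$,
\[
|(f-g_n)(z)|\le C\exp\Big\{-2nu(z)+\sum_{G(z_{j,n})<\tau}\gr_D(z,z_{j,n})\Big\},\qquad z\in X.
\]
The sum has boundedly many terms, so $g_n\to f$ in capacity on $X$.
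\item[(c)] The measures $\frac1n\sum_j\delta_{z_{j,n}}$ converge weak$^*$ to $\mu$.
\item[(d)] If $f$ has a pole of order $l$ in $D\setminus K$, then every neighborhood of it contains at least $l$ poles of $g_n$ for large $n$.
\end{itemize}
\end{theorem}

To state the tool behind these theorems we move to the unit disk, with variable $\zeta$. We keep the letters $K,\mu,G,u$ for the objects pulled back by $\varphi$. Choose a finite Blaschke product $b$ such that $b\cdot(f\circ\varphi)$ is bounded on $\D\setminus K$. Splitting its Laurent series near $\T$ gives
\begin{equation}
\label{eq:F}
b\cdot(f\circ\varphi)=F+h,\qquad h\in H^\infty,
\end{equation}
where $F$ is bounded and holomorphic in $\overline\C\setminus K$.

The function $G$ extends harmonically across $\T$ by reflection, and its gradient does not vanish on $\T$. As $\mu$ has mass one, $w:=\exp(G+i\widetilde G)$ is single-valued and univalent near $\T$, and $1/w$ has winding number one. Fix $r_0>1$ so close to $1$ that a neighborhood of the annulus $r_0^{-1}\le|\zeta|\le r_0$ does not meet $K$, contains no zero or pole of $b$, and is mapped conformally by $w$.

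At each $a\in K$ there are an integer $m\ge1$ and a conformal coordinate $z=e^{x+i\theta}$, vanishing at $a$, such that
\begin{equation}
\label{eq:normal}
u=|z|^{m/2}\,|\sin(m\theta/2)|;
\end{equation}
see the Appendix. We let $\theta$ range over $\R$ and put
\[
S_j:=\{2\pi j/m\le\theta\le2\pi(j+1)/m\},\qquad j\in\Z.
\]
Since $f$ is algebraic and $F$ is bounded, there is $N\ge1$ such that $F$ is given inside $S_j$ by a convergent power series $F_j$ in $t:=e^{(x+i\theta)/N}$. These series satisfy
\begin{equation}
\label{eq:branches}
F_{j+m}(x,\theta+2\pi)=F_j(x,\theta),\qquad F_j\not\equiv F_{j-1}.
\end{equation}
In particular there are only finitely many of them. Call $a$ \emph{ordinary} if $m=2$ and $F_0,F_1$ are holomorphic in $z$ with $F_0(0)\ne F_1(0)$. The other points of $K$, the \emph{vertices}, form a finite set $Z$.

Given $\nu\ge0$ and holomorphic functions $Q,P$, define
\[
\Nn_\nu:=\max\big\{e^{-\nu u}|Q|,\ e^{\nu u}|QF-P|\big\}
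\]
off $K$. On $K$ we define $\Nn_\nu$ as the upper limit, so that it is upper semicontinuous.

\begin{theorem}
\label{thm:max}
There are constants $C$ and $k$ such that, for $r\in\{1,r_0\}$, all $\nu\ge0$, and all $Q,P$ holomorphic in $|\zeta|<r$,
\[
\Nn_\nu(\zeta)\prod_{a\in Z}|\zeta-a|^k\le C\limsup_{|\xi|\to r}\Nn_\nu(\xi),\qquad|\zeta|<r.
\]
\end{theorem}

\section{Proofs}
\label{sec:proofs}

The letter $C$ denotes positive constants that may change from line to line. They never depend on $n$, $\nu$, $Q$, or $P$. Theorem~\ref{thm:max} requires four lemmas. The first one provides a differential equation satisfied by finitely many prescribed germs.

\begin{lemma}
\label{lem:field}
Let $y_1,\dots,y_d$ be distinct holomorphic germs at $t=0$. There are $t_0,M,C>0$ and a locally Lipschitz function $V$ on $\{0<|t|<t_0\}\times\C$ such that
\begin{itemize}
\item[(i)] $V(t,y)=0$ for $|y|\ge M$, and $|V(t,y)-V(t,\tilde y)|\le C|y-\tilde y|/|t|$ for all $y,\tilde y$;
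\item[(ii)] a local holomorphic solution of $y'=V(t,y)$ passes through every point;
\item[(iii)] each $y_j$ is a solution.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the largest order of vanishing of $y_i-y_j$, $i\ne j$. Take disjoint closed disks of a common radius $\varepsilon$ around the distinct values $y_j(0)$, and set $V=0$ when $y$ is outside these disks. Consider one disk. After a translation its center is $0$.

Suppose that only one germ $y_j$ vanishes at $0$. Let $\chi$ be a smooth function with compact support in $|c|<\varepsilon$ and $\chi(0)=1$. For small $t$ the map $c\mapsto c+\chi(c)y_j(t)$ is a diffeomorphism of the disk that is $C^1$-close to the identity. The formula
\[
V\big(t,c+\chi(c)y_j(t)\big):=\chi(c)y_j'(t)
\]
then gives (i)--(iii) in this disk. This case also starts the induction.

Suppose that several germs $y_j$ vanish at $0$. The induction hypothesis applies to the quotients $y_j/t$ and gives $\widetilde V$ and $\widetilde M$. We may assume that $|y_j/t|<\widetilde M$ and $\widetilde M|t|<\varepsilon/e$. Set
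\[
V(t,y):=\begin{cases}
y/t+t\widetilde V(t,y/t),&|y|\le\widetilde M|t|,\\[2pt]
\beta\,y/t,&\widetilde M|t|\le|y|\le\varepsilon,
\end{cases}
\qquad
\beta:=\frac{\log(|y|/\varepsilon)}{\log(\widetilde M|t|/\varepsilon)}.
\]
The formulas agree for $|y|=\widetilde M|t|$, and $V=0$ for $|y|=\varepsilon$. In the second region $0\le\beta\le1$ and $|\nabla_y\beta|\le1/|y|$, so (i) holds. In the first region the solutions are those of $\widetilde V$ multiplied by $t$, which gives (iii). Through a point $(t_*,y_*)$ of the second region, with $\beta=\beta_*$ there, passes the solution $y_*(t/t_*)^{\beta_*}$, because $\beta$ is constant along it.
\end{proof}

\begin{lemma}
\label{lem:wronskian}
Let $V$ be as above, put $V(t,\infty):=0$, and fix $0<t_1<\min\{t_0,1/2\}$. For $Q\not\equiv0$ and $P$ holomorphic on $|t|\le t_1$, define
\[
W:=QP'-Q'P-Q^2V(t,P/Q).
\]
Then $|W(t)|\le C|t|^{-C}\max_{|\xi|=t_1}|W(\xi)|$ for $0<|t|\le t_1$.
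\end{lemma}

\begin{proof}
The function $W$ is locally Lipschitz in the punctured disk and is $O(1/|t|)$ at the origin. Where $Q\ne0$ we have $W=Q^2\omega$, with $y:=P/Q$ and $\omega:=y'-V(t,y)$. Let $\omega$ be differentiable at $t_*$, and let $y_*$ be a holomorphic solution with $y_*(t_*)=y(t_*)$. Then
\[
\omega=(y-y_*)'-\big[V(t,y)-V(t,y_*)\big].
\]
The first term is holomorphic and equals $\omega(t_*)$ at $t_*$. By (i), the bracket is at most $(C|\omega(t_*)|/|t_*|+o(1))|t-t_*|$ in modulus. Hence $|\bar\partial W|\le C|W|/|t|$ almost everywhere.

We conclude as in the similarity principle of Bers and Vekua. Let $\alpha$ be the Cauchy transform over $|t|<t_1$ of $\bar\partial W/W$, taken to be $0$ where $W=0$. Then $\alpha$ is continuous off the origin and $|\alpha(t)|\le C\log(1/|t|)$. By Weyl's lemma $We^{-\alpha}$ is holomorphic in the punctured disk. Thus $t^lWe^{-\alpha}$ is holomorphic in the whole disk for an integer $l$ independent of $Q$ and $P$. The maximum principle for this function gives the claim.
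\end{proof}

In the next two lemmas we fix a vertex and use the notation of \eqref{eq:normal}--\eqref{eq:branches}. Fix $\delta<1/e$ so small that, on $0<|z|\le2\delta$, there is no other vertex, distinct $F_j$ take distinct values, $|t|<1/2$, and the function $V$ that Lemma~\ref{lem:field} attaches to the $F_j$ is defined. For $Q,P$ holomorphic on $|z|\le2\delta$, write
\[
R_j:=QF_j-P,\qquad |s|:=\max\{|Q|,|P|\}.
\]
Since the $F_j$ are bounded, $|s|$ is comparable to $\max\{|Q|,|R_j|\}$ for every $j$. Therefore
\begin{equation}
\label{eq:crude}
C^{-1}e^{-\nu u}|s|\le\Nn_\nu\le Ce^{\nu u}|s|.
\end{equation}
With a constant $A\ge1$ to be chosen, and for large $\nu$, put
\[
\delta_\nu:=\Big(\frac{A\log\nu}\nu\Big)^{2/m}\ge\nu^{-2},\qquad
\In:=\max_{|z|\le e\delta_\nu}|s|,\qquad
\Out:=\max_{\delta/e\le|z|\le\delta}\Nn_\nu.
\]

\begin{lemma}
\label{lem:neck}
There are $A$ and $k_0$ such that, for every $\kappa\ge0$ and all large $\nu$,
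\begin{equation}
\label{eq:neck}
|z|^{\kappa+k_0}\Nn_\nu(z)\le C(\kappa)\max\big\{\Out,\ \nu^{k_0}\delta_\nu^\kappa\,\In\big\},\qquad|z|\le\delta.
\end{equation}
Moreover, there is a constant $C_1$ such that
\begin{equation}
\label{eq:poly}
\Nn_\nu(z)\le\nu^{C_1}\max\{\Out,\In\},\qquad|z|\le\delta.
\end{equation}
\end{lemma}

\begin{proof}
For $|z|\le e\delta_\nu$ both bounds follow from \eqref{eq:crude}. For $|z|\ge\delta_\nu$, \eqref{eq:poly} follows from \eqref{eq:neck} with $\kappa=0$. It remains to prove \eqref{eq:neck} on the cylinder $\log\delta_\nu\le x\le\log\delta$.

Let $J_j:=F_j-F_{j-1}$. Then $\log|J_j|=\ell_j(x)+O(e^{x/N})$, where $\ell_j$ is affine and $\ell_{j+m}=\ell_j$. We need harmonic functions $\alpha_j(x,\theta)$, $j\in\Z$, such that
\begin{equation}
\label{eq:alpha}
\alpha_{j-1}+\alpha_j=-\ell_j,\qquad\alpha_{j+m}(x,\theta+2\pi)=\alpha_j(x,\theta).
\end{equation}
The first relation determines all $\alpha_j$ from $\alpha_0$, and gives $\alpha_m=(-1)^m\alpha_0+\ell(x)$ with $\ell$ affine. The second one holds if we take $\alpha_0=\ell/2$ for odd $m$, and $\alpha_0=-\theta\ell(x)/2\pi$ for even $m$. On $S_{j-1}\cup S_j\cup S_{j+1}$ we have $|\alpha_j|\le C|x|$.

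The harmonic function $u_j:=(-1)^je^{mx/2}\sin(m\theta/2)$ equals $u$ on $S_j$ and $-u$ on $S_{j\pm1}$. Define
\[
X_j:=\log|R_j|+\nu u_j+\alpha_j,\qquad
v:=\max\{X_{j-1},X_j\}\quad\text{for}\quad-\frac\pi m\le\theta-\frac{2\pi j}m<\frac\pi m.
\]
Each $X_j$ is subharmonic. By \eqref{eq:branches} and \eqref{eq:alpha}, $v$ is $2\pi$-periodic in $\theta$. From $R_j-R_{j-1}=QJ_j$ we get
\begin{equation}
\label{eq:vN}
\log\Nn_\nu-C|x|\le v\le\log\Nn_\nu+C|x|.
\end{equation}

We claim that, on each disk of radius $\pi/4m$ contained in the cylinder, $v$ differs from a subharmonic function by $O(e^{x/N})$. If the disk meets no bisector of a sector, $v$ itself is subharmonic there. If it meets the bisector of $S_j$, then it lies in $S_j$, and $u\ge e^{mx/2}/\sqrt2$ on it. By \eqref{eq:alpha},
\[
e^{X_{j\pm1}}=\big(1+O(e^{x/N})\big)Y_\pm,\qquad
Y_+:=\Big|\frac{R_{j+1}}{J_{j+1}}\Big|e^{-\nu u-\alpha_j},\quad
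Y_-:=\Big|\frac{R_{j-1}}{J_j}\Big|e^{-\nu u-\alpha_j}.
\]
The identity $R_{j+1}/J_{j+1}+R_{j-1}/J_j=R_j(1/J_{j+1}+1/J_j)$ yields
\[
|Y_+-Y_-|\le e^{X_j}e^{-2\nu u+C|x|}.
\]
Here $2\nu u\ge A\log\nu$ and $|x|\le2\log\nu$. We fix $A$ so large that the last exponential is at most $e^{x/N}$. Then $\max\{X_j,X_{j+1}\}$ and $\max\{X_j,X_{j-1}\}$ differ by $O(e^{x/N})$, which proves the claim.

The mean of $e^{x/N}$ over a circle of radius $\pi/4m$ exceeds its value at the center by a fixed multiple of that value. Hence, for a large constant $A_1$, the function $v+A_1e^{x/N}+\kappa x$ is smaller at the center of each such circle than its mean over the circle, by at least $\delta_\nu^{1/N}$. Its supremum over the cylinder is therefore its supremum over the two end bands of width one. On these bands we use \eqref{eq:vN} and \eqref{eq:crude}, and \eqref{eq:neck} follows.
\end{proof}

By \eqref{eq:neck}, any loss of a power of $\nu$ near the vertex can be absorbed by increasing $\kappa$. So the following estimate will be enough.

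\begin{lemma}
\label{lem:inner}
There is a constant $C_*$ such that $\In\le\nu^{C_*}\Out$ for all large $\nu$.
\end{lemma}

\begin{proof}
\emph{Case 1: $m$ is even, and $F_j$ is the same series for all $j$ of one parity.} After rotating $z$ we may assume that $F_j=F_0$ for even $j$. By \eqref{eq:branches}, $F_0$ and $R_0$ are holomorphic in $z$. Let $\Phi:=\exp(-i\nu z^{m/2})$, so that $|\Phi|=e^{\nu u}$ on even sectors and $|\Phi|=e^{-\nu u}$ on odd ones. We have $|R_0\Phi|\le C\Out$ on $|z|=\delta$, hence in the whole disk.

Cutting off in $\theta$ inside the even sectors, we obtain a smooth function $H$ on the punctured disk that equals $1/(F_j-F_0)$ on each odd sector $S_j$ and satisfies $|H|+|\bar\partial H|\le C|z|^{-l}$ for some integer $l$. Put
\[
Y:=z^{l+1}(Q+HR_0)/\Phi.
\]
On an odd sector $Q+HR_0=R_j/(F_j-F_0)$. It follows that $|Y|\le C\Out$ on $|z|=\delta$. The derivative $\bar\partial Y=z^{l+1}R_0\bar\partial H/\Phi$ is supported in the even sectors, where $|R_0/\Phi|\le|R_0\Phi|$. So $|\bar\partial Y|\le C\Out$, and the Cauchy--Pompeiu formula gives $|Y|\le C\Out$ for $|z|\le\delta/2$. On $|z|=e\delta_\nu$ the quantities $|\Phi|^{\pm1}$, $1/|z|$, and $|H|$ are at most $\nu^C$. Thus $|R_0|+|Q|\le\nu^C\Out$ there, as required.

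\emph{Case 2: the condition of Case 1 fails.} By continuity we may assume that $Q\not\equiv0$. Suppose that $\In=1$ and $\Out<\nu^{-C_*}$. We shall reach a contradiction when $C_*$, and then $\nu$, are large enough. Pick $z_*$ with $|z_*|\le e\delta_\nu$ and $|s(z_*)|=1$. By \eqref{eq:poly},
\begin{equation}
\label{eq:poly2}
\Nn_\nu\le\nu^{C_1},\qquad|z|\le\delta.
\end{equation}
Fix $C_2>0$ such that
\begin{equation}
\label{eq:sep}
|F_i-F_j|\ge\nu^{-C_2}\quad\text{for }\delta_\nu\le|z|\le\delta,\quad\text{whenever }F_i\not\equiv F_j.
\end{equation}

Let $\Lambda\ge3$ be a constant, depending only on $m,A,C_1,C_2$, to be chosen at the end. By \eqref{eq:crude} and \eqref{eq:poly2}, $|s|\le\nu^{C(\Lambda)}$ for $|z|\le20\Lambda\delta_\nu$. We apply the minimum modulus theorem to whichever of $Q,P$ has modulus one at $z_*$. It gives a radius $\varrho\in[\Lambda\delta_\nu,2\Lambda\delta_\nu]$ such that
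\begin{equation}
\label{eq:minmod}
|s|\ge\nu^{-C(\Lambda)}\quad\text{on }|z|=\varrho.
\end{equation}

Regard $Q,P$ as functions of $t$ and form $W$ as in Lemma~\ref{lem:wronskian}. Since $F_j'=V(t,F_j)$,
\[
W=Q'R_j-QR_j'+Q^2\big[V(t,F_j)-V(t,P/Q)\big],
\]
and the last term is at most $C|QR_j|/|t|$ in modulus. Let $z\in S_j$ with $|z|=\delta/2$. On the disk of radius $1/\nu$ around $z$ we have
\[
|Q|\le C\Out e^{\nu u(z)},\qquad|R_j|\le C\Out e^{-\nu u(z)}.
\]
Indeed, $\nu u$ varies by $O(1)$ on this disk, and $\nu u=O(1)$ on it if it leaves $S_j$. Cauchy's estimate now gives $|W|\le C\nu\Out^2$ on $|z|=\delta/2$. By Lemma~\ref{lem:wronskian}, $|W|\le\nu^{C-2C_*}$ on $|z|=\varrho$. In view of \eqref{eq:minmod}, we can fix $C_*=C_*(\Lambda)$ so that
\begin{equation}
\label{eq:Wsmall}
|W|\le\nu^{-C_2-1}|s|^2\quad\text{on }|z|=\varrho.
\end{equation}

On this circle put $y:=P/Q$ and $d_j(\theta):=\min\{1,|y-F_j|\}$. The function $d_j$ is Lipschitz and $2\pi N$-periodic. Where $d_j<1$ we have $|s|\le C|Q|$ and
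\[
(y-F_j)'=W/Q^2+V(t,y)-V(t,F_j).
\]
As $|\partial t/\partial\theta|\le|t|$, it follows from \eqref{eq:Wsmall} that $|\partial_\theta d_j|\le C(d_j+\nu^{-C_2-1})$ almost everywhere. By Gronwall's inequality,
\[
\max_\theta d_j\le C\big(\min_\theta d_j+\nu^{-C_2-1}\big).
\]

Let $\mathcal J:=\{j\in\Z:\min_\theta d_j<\nu^{-C_2-1}\}$. By the last inequality and \eqref{eq:sep}, all $F_j$ with $j\in\mathcal J$ coincide when $\nu$ is large. By \eqref{eq:branches}, $\mathcal J$ is invariant under $j\mapsto j+m$ and contains no two consecutive integers. If it contained half of the residues modulo $m$, we would be in Case~1. So it contains at most $(m-1)/2$ of them.

On the circle $|z|=\varrho$ we always have $|s|\le C\nu^{C_1}e^{\nu u}$. In a sector $S_j$ with $j\notin\mathcal J$ we have the better bound
\[
|s|\le C\max\{|Q|,|R_j|\}=C|R_j|/d_j\le C\nu^{C_1+C_2+1}e^{-\nu u}.
\]
Hence, with $C_3:=C_1+C_2+2$,
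\[
\log|s|\le C_3\log\nu+\nu\varrho^{m/2}\,\epsilon(\theta)|\sin(m\theta/2)|,
\]
where $\epsilon=1$ on $S_j$ for $j\in\mathcal J$ and $\epsilon=-1$ on the other sectors. The mean of $\epsilon(\theta)|\sin(m\theta/2)|$ over the circle is at most $-2/\pi m$. The Poisson kernel of the disk $|z|<\varrho$ at $z_*$ is $1+O(1/\Lambda)$. Since $\log|s|$ is subharmonic, for large $\Lambda$ we obtain
\[
0=\log|s(z_*)|\le C_3\log\nu-\frac{\nu\varrho^{m/2}}{\pi m}\le\Big(C_3-\frac{A\Lambda^{m/2}}{\pi m}\Big)\log\nu.
\]
Taking $\Lambda$ so large that also $A\Lambda^{m/2}>\pi mC_3$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Combine Lemma~\ref{lem:inner} with \eqref{eq:neck}, taking $\kappa$ so large that $\nu^{k_0+C_*}\delta_\nu^\kappa\le1$. At each vertex we get constants $C$ and $k_1$ such that
\begin{equation}
\label{eq:vertex}
|z|^{k_1}\Nn_\nu(z)\le C\max_{\delta/e\le|\xi|\le\delta}\Nn_\nu(\xi),\qquad|z|\le\delta.
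\end{equation}
This was proved for large $\nu$. For bounded $\nu$ it follows from \eqref{eq:crude} and the maximum principle for $Q$ and $P$.

Put $\psi(\zeta):=|\zeta|^2+\sum_{a\in Z}\log|\zeta-a|$. It suffices to find $k$, independent of $\nu,Q,P$, such that the upper semicontinuous function $\log\Nn_\nu+k\psi$ cannot attain a finite maximum in $|\zeta|<r$. Off $K$ this function is strictly subharmonic, so a maximum point would lie on $K\setminus Z$.

Choose $\varepsilon>0$ so that, at each vertex, $\psi(\xi)-\psi(z)\ge\frac12\log(1/|z|)\ge1$ whenever $|z|\le\varepsilon$ and $\delta/e\le|\xi|\le\delta$. For large $k$, \eqref{eq:vertex} excludes a maximum point with $|z|\le\varepsilon$.

The rest of $K$ lies in a compact set of ordinary points. Near such a point $|F_0-F_1|$ is bounded below and $R_1-R_0=Q(F_1-F_0)$. So $\log\Nn_\nu$ differs by at most a constant from the subharmonic function
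\[
\max\{\log|R_0|+\nu\im z,\ \log|R_1|-\nu\im z\}.
\]
By compactness this holds with one constant $C$ on disks of one radius $r_1$ in the $\zeta$-plane. The mean of $\log\Nn_\nu+k\psi$ over the boundary of such a disk exceeds its central value by at least $kr_1^2-2C$, which is positive for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $p<\infty$. We work in the disk, writing $f$ and $g$ for $f\circ\varphi$ and $g\circ\varphi$. Suppose that $\|f-g\|_p\le Me^{-2\nu L}$ with $\nu\ge0$. Let $B$ be the Blaschke product whose zeros are the poles $\zeta_j$ of $g$. Let $O$ be the outer function with
\[
|O|=\max\{1,e^{2\nu L}|f-g|\}\quad\text{on }\T.
\]
Then $|O|\ge1$ and $\log|O(0)|\le M^p/p$. By Harnack's inequality, $O$ is bounded on compact subsets of $\D$ in terms of $M$ and $p$.

Take $Q:=B/O$ and $P:=B(bg-h)/O$. By \eqref{eq:F}, $QF-P=Bb(f-g)/O$. The function $P$ is in $H^p$ and has bounded boundary values, so it is bounded. Almost everywhere on $\T$ we have $|Q|\le1$ and $|QF-P|\le e^{-2\nu L}$. As both functions are bounded and holomorphic near $\T$, the upper limit of $\Nn_\nu$ on $\T$ is at most $e^{-\nu L}$. Theorem~\ref{thm:max} gives
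\begin{equation}
\label{eq:two}
\log|B|\le-\nu G+U,\qquad\log|Bb(f-g)|\le-2\nu L+\nu G+U,
\end{equation}
where $U:=\log|O|+k\sum_{a\in Z}\gr_\D(\cdot,a)+C$. Integrating the first inequality against $\mu$, and using $\int\gr_\D(\cdot,a)\,d\mu=G(a)\le L$, we get
\begin{equation}
\label{eq:sum}
\sum_jG(\zeta_j)\ge\nu L-C(M,p).
\end{equation}
If $\|f-g\|_p\le1$, this with $M=1$ is the assertion. Otherwise there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
We use the previous proof with $g=g_n$ and $\nu=n$. If $g_n$ has $l_n\le n$ poles, then \eqref{eq:sum} reads $(n-l_n)L+\sum_ju(\zeta_j)\le C$. This is (a).

Put $\Xi:=U-nG-\log|B|$. By \eqref{eq:two},
\begin{equation}
\label{eq:Xi}
\Xi\ge0,\qquad\log|b(f-g_n)|\le-2nu+\Xi.
\end{equation}
Fix a small $\tau'\in(0,\tau)$, and let $\mu'$ be the Green equilibrium distribution on $\{G\ge\tau'\}$. It is carried by $\{G=\tau'\}$ and its potential is $\min\{G,\tau'\}$. Hence
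\[
\int\Xi\,d\mu'=\int U\,d\mu'-n\tau'+\sum_j\min\{G(\zeta_j),\tau'\}\le C.
\]
The set $\Delta:=\{\zeta\in\D:G<\tau\}$ is connected, since by the minimum principle each of its components reaches $\T$. The function $\Xi-\sum_{\zeta_j\in\Delta}\gr_\Delta(\cdot,\zeta_j)$ is nonnegative and harmonic in $\Delta$. By Harnack's inequality it is bounded on compact subsets, uniformly in $n$. As $\gr_\Delta\le\gr_\D$, (b) follows from \eqref{eq:Xi}.

The same bound shows that $\Xi/n\to0$, and so $-\frac1n\log|B|\to G$, in $L^1_{\rm loc}(\D\setminus K)$. By (a), any weak$^*$ limit point of the counting measures is a probability measure on $K$. Its Green potential equals $G$ off $K$, hence almost everywhere, so it is $\mu$. This proves (c).

For (d), take a small closed disk around the pole, containing no other singularity of $f$. Let $\pi_n$ be the monic polynomial whose zeros are the poles of $g_n$ in this disk. By (a) and (b), $\pi_n(f-g_n)\to0$ uniformly on a smaller concentric circle. If $\deg\pi_n<l$ infinitely often, a subsequence of $\pi_n$ converges to a monic polynomial $\pi$ of degree less than $l$. On that circle $\pi f$ is then a uniform limit of functions holomorphic in the disk. This is impossible, since $\pi f$ has a pole at the center.
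\end{proof}

We turn to the upper bound. Fix $\tau_0>0$ so small that $\{\zeta\in\D:G\le\tau_0\}$ lies in $|\zeta|>r_0^{-1/2}$. For $0<\tau\le\tau_0$ let
\[
D_\tau:=\{\zeta\in\D:G>\tau\},\qquad\Omega_\tau:=\overline\C\setminus\varphi(\overline{D_\tau}).
\]
Both are Jordan domains with analytic boundary, $0\in D_\tau$, and $E\subset\Omega_\tau$. We identify $\Omega_\tau\setminus E$ with the ring $\{0<G<\tau\}$ by means of $\varphi$. Functions on this ring are also regarded as $2\pi i$-periodic functions of $\xi=\log w$ in the strip $0<\re\xi<\tau$.

\begin{lemma}
\label{lem:carleson}
Let $4\eta\le\tau_0$, and let $\phi$ be bounded and holomorphic in $\{0<G<4\eta\}$. There is $q\in H^\infty(\Omega_{4\eta})$ such that
\[
|\phi-q|\le C_0\max_{G=\eta/2}|\phi|\quad\text{on }\{\eta<G<4\eta\},
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Assume that the maximum is at most $1$. Let $\lambda$ be any conformal map of $\Omega_{4\eta}$ onto $\D$, and let $\gamma$ be the image of $\{G=\eta/2\}$. Consider the mean of $\log|\lambda|$ over a period of the line $\re\xi=x$. It is continuous in $x$ and tends to $0$ as $x\to4\eta$. Its derivative is a winding number, equal to $0$ or $1$. Hence this mean is at least $-4\eta$.

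The Schwarz--Pick lemma on disks of radius $\eta/2$ gives
\[
\Big|\frac{d\lambda}{d\xi}\Big|\le\frac2\eta(1-|\lambda|^2)\le\frac4\eta\log\frac1{|\lambda|},\qquad\re\xi=\eta/2.
\]
So $\gamma$ has length at most $32\pi$. This holds for every choice of $\lambda$, and therefore arclength on $\gamma$ is a Carleson measure with an absolute constant. Regarding $\phi$ as a function of $\lambda$, we get for $v\in H^1$
\[
\Big|\int_\T\phi v\,d\lambda\Big|=\Big|\int_\gamma\phi v\,d\lambda\Big|\le C\|v\|_1.
\]
By duality there is $q\in H^\infty(\Omega_{4\eta})$ with $|\phi-q|\le C$ almost everywhere on $\partial\Omega_{4\eta}$, where $C$ is absolute.

Now let $\eta<G(a)<4\eta$ and choose $\lambda$ with $\lambda(a)=0$. Then $\log(1/|\lambda|)$ is positive and harmonic in $0<\re\xi<\eta$. On the middle line its gradient is thus at most $(4/\eta)\log(1/|\lambda|)$, whence $\int_\gamma|d\lambda/\lambda|\le32\pi$. Since $\gamma$ does not surround $0$, Cauchy's formula gives
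\[
(\phi-q)(a)=\frac1{2\pi i}\int_\T(\phi-q)\frac{d\lambda}\lambda-\frac1{2\pi i}\int_\gamma\phi\,\frac{d\lambda}\lambda,
\]
and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:split}
There are constants $A$ and $C$ such that the following holds for all large $n$, with $\eta:=A/n$ and $\vartheta:=w^{2n}/b$. Every bounded holomorphic function $\phi$ on the ring $\Sigma:=\{\eta<G<4\eta\}$ can be written as
\[
\phi=q+\vartheta\beta,\qquad q\in H^\infty(\Omega_{4\eta}),\quad\beta\in H^\infty(D_\eta),\qquad\|q\|_\infty+\|\beta\|_\infty\le C\|\phi\|_\Sigma.
\]
\end{lemma}

\begin{proof}
Let $\|\phi\|_\Sigma=1$. It is enough to find $q$ and $\beta$ of norm at most $C$ with $\|\phi-q-\vartheta\beta\|_\Sigma\le1/2$, since one can then iterate and sum. Take $A\ge2$ and define
\[
\mathsf k(\xi):=\eta e^{n\xi}\frac{\sinh(\xi/\eta)}{\xi^2},\qquad
I_c(\xi):=\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}\mathsf k(\xi-\xi')\phi(\xi')\,d\xi',\quad\eta<c<4\eta.
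\]
The function $I_c$ is $2\pi i$-periodic. With $x=\re\xi-c\ne0$ we have
\[
|I_c(\xi)|\le\frac{\eta}{2|x|}\,e^{nx+|x|/\eta}.
\]
The only singularity of $\mathsf k$ is a simple pole at $0$ with residue $1$. Hence $\phi=\phi_1+\phi_2$ on $\Sigma$, where $\phi_1:=-I_c$ for any $c>\re\xi$ and $\phi_2:=I_c$ for any $c<\re\xi$. These functions are holomorphic in $\re\xi<4\eta$ and $\re\xi>\eta$, respectively. Letting $c$ tend to $4\eta$ and to $\eta$, we find
\[
|\phi_1|\le e^{1-A}\quad\text{for }G\le3\eta,\qquad|\phi_2|\le2e^{3nG/2}\quad\text{for }\eta<G\le\tau_0.
\]
For $G\le2\eta$ the second bound comes from $\phi_2=\phi-\phi_1$.

Thus $\phi_1$ is bounded on $\{0<G<4\eta\}$. Lemma~\ref{lem:carleson} gives $q$ with $\|\phi_1-q\|_\Sigma\le C_0e^{1-A}$. Fix $A$ so that this is at most $1/4$.

Next, $|\phi_2/\vartheta|\le2e^{-nG/2}$ on $\{\eta<G\le\tau_0\}$. Cauchy's formula in the $\zeta$-plane gives $\phi_2/\vartheta=\beta+\phi_3$. Here $\beta$ is holomorphic in $D_\eta$, and $\phi_3$ is the Cauchy integral over $\{G=\tau_0\}$. On $\Sigma$ we have $|\phi_3|\le Ce^{-n\tau_0/2}$ and $|\vartheta|\le Ce^{8A}$. So $\|\vartheta\phi_3\|_\Sigma\le1/4$ for large $n$, and $\|\phi-q-\vartheta\beta\|_\Sigma\le1/2$. Finally, $\beta$ and then $q$ are bounded on $\Sigma$ independently of $n$. By the maximum principle the same bounds hold in $D_\eta$ and $\Omega_{4\eta}$.
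\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Only the upper bound remains. On the annulus $r_0^{-1}\le|\zeta|\le r_0$ consider the holomorphic matrix
\[
T:=\begin{pmatrix}(\rho w)^n&0\\(\rho w)^{-n}F&-(\rho w)^{-n}\end{pmatrix},\qquad\det T=-1.
\]
Since $|\rho w|=e^{-u}$, the maximum norm of the vector $T(Q,P)^{\mathsf T}$ is $\Nn_n$.

By spectral factorization of $T^*T$, there is a matrix $\Psi$ such that $\Psi^{\pm1}$ are bounded and holomorphic in $|\zeta|<r_0$ and $T\Psi$ is unitary almost everywhere on $|\zeta|=r_0$. Then $|\det\Psi|\equiv1$. Theorem~\ref{thm:max}, applied to the columns of $\Psi$, shows that $T\Psi$ is bounded in the annulus uniformly in $n$. Its determinant has modulus one, so its inverse is uniformly bounded too.

Let $\varepsilon>0$ be a small constant, to be fixed below. Let $\Pi$ be the Laurent series of $(T\Psi)^{-1}$, truncated to the powers $\zeta^j$ with $|j|\le l$. For some $l=l(\varepsilon)$ independent of $n$, the entries $m_{ij}$ of $T\Psi\Pi$ satisfy
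\[
|m_{ij}-\delta_{ij}|\le\varepsilon\quad\text{for }r_0^{-1/2}\le|\zeta|\le1.
\]

Let $n$ be large and let $\eta,\vartheta,\Sigma$ be as in Lemma~\ref{lem:split}. For $\beta$ in the unit ball of $H^\infty(D_\eta)$, put
\[
\begin{pmatrix}Q\\P\end{pmatrix}:=\zeta^l\,\Psi\Pi\begin{pmatrix}1\\\beta\end{pmatrix},\qquad g:=\frac{h+P/Q}b.
\]
The functions $Q$ and $P$ are holomorphic in $D_\eta$, and $Q=\zeta^l(\rho w)^{-n}(m_{11}+m_{12}\beta)$ on $\Sigma$. By the argument principle $Q$ has $n+l$ zeros in $D_\eta$. So $g$ has at most $n+l+\deg b$ poles there. By \eqref{eq:F}, on $\Sigma$,
\begin{equation}
\label{eq:err}
f\circ\varphi-g=\rho^{2n}\vartheta\,\big(\beta+\mathcal K(\beta)\big),\qquad
\mathcal K(\beta):=\frac{m_{21}+m_{22}\beta}{m_{11}+m_{12}\beta}-\beta.
\end{equation}
As a map from the unit ball of $H^\infty(D_\eta)$ to $H^\infty(\Sigma)$, $\vartheta\mathcal K$ is bounded by $C\varepsilon$ and has Lipschitz constant at most $C\varepsilon$.

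We now choose $\beta$ so that the right-hand side of \eqref{eq:err} extends holomorphically across $E$. Start with $\beta_0:=0$ and $\phi_0:=\vartheta\mathcal K(0)$. Given $\beta_j$ and $\phi_j$, write $\phi_j=q_j+\vartheta\beta_j^*$ by Lemma~\ref{lem:split} and set
\[
\beta_{j+1}:=\beta_j-\beta_j^*,\qquad\phi_{j+1}:=\vartheta\big(\mathcal K(\beta_{j+1})-\mathcal K(\beta_j)\big).
\]
By induction $\|q_j\|_\infty+\|\beta_j^*\|_\infty\le(C\varepsilon)^{j+1}$, with $C$ independent of $\varepsilon$ and $n$. Fix $\varepsilon$ so that $C\varepsilon\le1/2$. Then the $\beta_j$ stay in the unit ball and converge to some $\beta$, and $q:=\sum_jq_j$ satisfies $\|q\|_\infty\le1$. Summing the relations $\phi_j=q_j+\vartheta\beta_j^*$ gives $\vartheta\mathcal K(\beta)=q-\vartheta\beta$.

For this $\beta$, \eqref{eq:err} says that $g\circ\varphi^{-1}=f-\rho^{2n}q$ on $\varphi(\Sigma)$. The left-hand side is meromorphic in $\varphi(D_\eta)$ and the right-hand side is holomorphic in $\Omega_{4\eta}$. These two domains cover the sphere and intersect in $\varphi(\Sigma)$. So the two sides define a rational function $r$ with
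\[
\deg r\le n+l+\deg b,\qquad\|f-r\|_E\le\rho^{2n}.
\]
Since $l$ and $\deg b$ do not depend on $n$, the theorem follows.
\end{proof}

\section{An Example}
\label{sec:ex}

The two-sided bounds of Theorem~\ref{thm:order} for $\sigma_{n,\infty}$ cannot in general be replaced by a limit. Let $E=\overline\C\setminus\D$, $0<c<1$, and
\[
f_m(z):=\sqrt{1-cz^{-m}},\qquad m\ge1.
\]
The best approximant to $f_m$ from $H^\infty_n(\D)$ is unique \cite{AAK71}. It is therefore invariant under rotation by $2\pi/m$, that is, a function of $z^m$. Consequently
\[
\sigma_{n,\infty}(f_m,E)=\sigma_{\lfloor n/m\rfloor,\infty}(f_1,E).
\]
The error is constant on blocks of $m$ consecutive indices. So for $m\ge2$ the ratio $\sigma_{n,\infty}/\rho^{2n}$, which is bounded above and below, does not converge.

\appendix
\section*{Appendix}

Let $K$ be a non-polar compact subset of $D$. The \emph{Green equilibrium distribution} $\mu$ is the probability measure on $K$ that minimizes $\iint\gr_D\,d\mu\,d\mu$, and the minimum is $1/\cp(E,K)$. These notions are invariant under conformal maps of $D$. If $K$ is a finite union of arcs, the potential $G$ of $\mu$ is continuous, equals $1/\cp(E,K)$ on $K$, and has finite Dirichlet integral. Convergence \emph{in capacity} on $X$ means that, for each $\varepsilon>0$, the logarithmic capacity of the subset of $X$ where the error exceeds $\varepsilon$ tends to zero. We refer to \cite{ST97} for this material.

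A compact set $K\subset D$ is \emph{admissible} if $\overline\C\setminus K$ is connected and $f$ has a single-valued meromorphic continuation to it.

\begin{thmS}[Stahl \cite{St85a,St85b}]
Among the admissible sets of minimal capacity $\cp(E,\cdot)$ there is a smallest one, $K$. It consists of finitely many open analytic arcs and their endpoints. On each open arc the two one-sided normal derivatives of $G$ are equal.
\end{thmS}

For Jordan domains this is the form given in \cite[Theorem~S]{BSY12}. The structure of $K$ for a general continuum reduces to that case. Indeed, let $\Gamma=\{G=\tau\}$ with $\tau$ small. By Gr\"otzsch's inequality, $1/\cp(E,K')\ge\tau+1/\cp(\Gamma,K')$ for compact $K'\subset\{G>\tau\}$, with equality for $K'=K$. So $K$ is also minimal relative to $\Gamma$. Note that the jump of $f$ cannot vanish identically on a subarc of $K$, since that subarc could be removed.

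To obtain \eqref{eq:normal}, observe that $u$ continues harmonically across each open arc as $-u$, by the equality of the normal derivatives. Hence $(2\partial u)^2$ is holomorphic away from the endpoints. It is integrable, so it has at most simple poles there. Let $m-2\ge-1$ be its order at $a\in K$. In a suitable local coordinate, $(2\partial u)^2d\zeta^2=-(m/2)^2z^{m-2}dz^2$ \cite[Sec.~6]{Str84}. Then $u=|\im z^{m/2}+\mathrm{const}|$ near $a$, and the constant vanishes because $u(a)=0$.

We also used the following classical results.

\smallskip
\noindent\emph{Minimum modulus theorem} \cite[Ch.~I, Thm.~11]{Lev}. Let $v$ be holomorphic with $|v|\le M$ on $|z|\le2eR$, let $|v(0)|=1$, and let $0<\varepsilon<1$. Then $|v|\ge M^{-C(\varepsilon)}$ on $|z|\le R$ outside a union of disks whose radii sum to at most $\varepsilon R$.

\smallskip
\noindent\emph{Carleson's embedding theorem} \cite[Ch.~II and VI]{Gar}. If all images of a curve $\gamma\subset\D$ under automorphisms of $\D$ have length at most $M$, then $\int_\gamma|v|\,|d\lambda|\le CM\|v\|_1$ for $v\in H^1$, with $C$ absolute.

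\smallskip
\noindent\emph{Duality} \cite[Ch.~IV]{Gar}. The distance from $\phi\in L^\infty(\T)$ to $H^\infty$ is attained, and it equals the supremum of $|\frac1{2\pi}\int_\T\phi v\,d\lambda|$ over the unit ball of $H^1$.

\smallskip
\noindent\emph{Spectral factorization} \cite{WM57}. A continuous positive definite matrix function on a circle equals $\Theta^*\Theta$ almost everywhere, where $\Theta$ and $\Theta^{-1}$ are bounded and holomorphic inside the circle.

\begin{thebibliography}{99}
\small

\bibitem{AAK71} V.~M. Adamyan, D.~Z. Arov, and M.~G. Krein. Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur--Takagi problem. \emph{Math. USSR-Sb.}, 15:31--73, 1971.

\bibitem{An17} V.~V. Andrievskii. On Chebyshev polynomials in the complex plane. arXiv:1701.06202.

\bibitem{Ap02} A.~I. Aptekarev. Sharp constants for rational approximations of analytic functions. \emph{Sb. Math.}, 193:1--72, 2002.

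\bibitem{AY15} A.~I. Aptekarev and M.~Yattselev. Pad\'e approximants for functions with branch points --- strong asymptotics of Nuttall--Stahl polynomials. \emph{Acta Math.}, 215:217--280, 2015.

\bibitem{BSY12} L.~Baratchart, H.~Stahl, and M.~Yattselev. Weighted extremal domains and best rational approximation. \emph{Adv. Math.}, 229:357--407, 2012.

\bibitem{BSY24} L.~Baratchart, H.~Stahl, and M.~Yattselev. $n$-th root optimal rational approximants to functions with polar singular set. arXiv:2405.16308.

\bibitem{BY09} L.~Baratchart and M.~Yattselev. Meromorphic approximants to complex Cauchy transforms with polar singularities. arXiv:0806.4681.

\bibitem{Gar} J.~B. Garnett. \emph{Bounded Analytic Functions}. Academic Press, 1981.

\bibitem{GR87} A.~A. Gonchar and E.~A. Rakhmanov. Equilibrium distributions and degree of rational approximation of analytic functions. \emph{Math. USSR-Sb.}, 62:305--348, 1989.

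\bibitem{Lev} B.~Ya. Levin. \emph{Distribution of Zeros of Entire Functions}. Amer. Math. Soc., 1980.

\bibitem{Rak16} E.~A. Rakhmanov. The Gonchar--Stahl $\rho^2$-theorem and associated directions in the theory of rational approximations of analytic functions. \emph{Sb. Math.}, 207:1236--1266, 2016. arXiv:1503.06620.

\bibitem{ST97} E.~B. Saff and V.~Totik. \emph{Logarithmic Potentials with External Fields}. Springer, 1997.

\bibitem{St85a} H.~Stahl. Extremal domains associated with an analytic function. I, II. \emph{Complex Variables Theory Appl.}, 4:311--338, 1985.

\bibitem{St85b} H.~Stahl. The structure of extremal domains associated with an analytic function. \emph{Complex Variables Theory Appl.}, 4:339--354, 1985.

\bibitem{St86} H.~Stahl. Orthogonal polynomials with complex-valued weight function. I, II. \emph{Constr. Approx.}, 2:225--251, 1986.

\bibitem{Str84} K.~Strebel. \emph{Quadratic Differentials}. Springer, 1984.

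\bibitem{WM57} N.~Wiener and P.~Masani. The prediction theory of multivariate stochastic processes. I, II. \emph{Acta Math.}, 98:111--150, 1957, and 99:93--137, 1958.

\bibitem{Ya13} K.~Yamanoi. Zeros of higher derivatives of meromorphic functions in the complex plane. \emph{Proc. London Math. Soc.}, 106:703--780, 2013.

\end{thebibliography}

\end{document}
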